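\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\Rog}{\mathsf R}
\newcommand{\Cf}{\mathrm{Cf}}
\newcommand{\Sal}{\mathrm{Sal}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ad}{\mathrm{ad}}
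\newcommand{\eps}{\varepsilon}

\title[Non-formal Salvetti complexes]{On certain non-formal Salvetti complexes associated with pseudoline arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Malcev Lie algebra of the fundamental group of the Salvetti complex of an oriented matroid. We construct an arrangement of twenty pseudolines whose Salvetti complex is not $1$-formal, and whose group is not the fundamental group of any smooth complex algebraic variety. We also show that the rational homotopy type of a Salvetti complex is not determined by the underlying matroid. Both phenomena occur in nilpotency class four and cannot occur earlier. The proof combines the monodromy of a flat connection with relations between meridians. The obstruction is the five-term relation of the Rogers dilogarithm.
\end{abstract}

\maketitle

\section*{Introduction}

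The complement of a complex hyperplane arrangement is a formal space \cite{Br}. Its rational homotopy type is therefore determined by its cohomology ring, the Orlik--Solomon algebra, and hence by the matroid of the arrangement. In particular, the Malcev Lie algebra of its fundamental group is the completed holonomy Lie algebra of the matroid \cite{Ko}. The group itself is not determined by the matroid \cite{Ry}, even for real arrangements \cite{AGV}, but these differences disappear over $\Q$.

For a real arrangement, Salvetti \cite{Sa} described the complexified complement by a finite cell complex. This complex is defined for every oriented matroid, realizable or not, and several theorems on arrangements remain true for it:
\begin{enumerate}
\item its cohomology ring is the Orlik--Solomon algebra of the underlying matroid (\cite{GR}, \cite{BZ});
\item it is aspherical when the oriented matroid is simplicial (\cite{Co}) or supersolvable (\cite{Mu}).
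\end{enumerate}
The proof of formality does not carry over, since it uses logarithmic differential forms. To our knowledge, it was not known whether all Salvetti complexes are formal, or even $1$-formal, nor whether their rational homotopy type depends only on the matroid. The closest result is due to Delucchi and Falk \cite{DF}, who show that the group of the non-Pappus arrangement is not the group of a complex arrangement. Their argument uses resonance varieties, that is, the cohomology ring, and does not bear on formality.

In this paper we answer these questions in the negative. We work in rank three, where oriented matroids are represented by pseudoline arrangements, and prove the following (Theorem \ref{main}).
\begin{enumerate}
\item There is an explicit arrangement of twenty pseudolines whose Salvetti complex is not $1$-formal. Its fundamental group is not that of any smooth complex algebraic variety.
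\item There are a real line arrangement and a pseudoline arrangement with the same matroid whose groups have non-isomorphic Malcev Lie algebras.
\item In both cases the difference is visible in the nilpotent quotient of class four. The quotient of class three of the Malcev Lie algebra is always the one predicted by the matroid.
\end{enumerate}

Our starting point is the method used by Maassarani \cite{Ma} for orbit configuration spaces of $\PP^1$, which goes back to Kohno and Drinfeld \cite{Dr}. The monodromy of a flat connection is compared with relations between meridians, known only up to conjugacy, and the resulting isomorphisms with a graded Lie algebra form a torsor. A pseudoline arrangement carries no logarithmic connection, but some of its subarrangements do, because they describe configuration spaces of two points on a punctured sphere. The relations between meridians force any grading of the whole Malcev Lie algebra to descend to these pieces. We then show that the gradings of the pieces cannot always be chosen compatibly.

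The steps are as follows. In Section 1 we introduce the Lie algebra $\fp$ of the two-point configuration space and its flat connection, and we determine its derivations of low degree. Section 2 recalls the definition of the Salvetti complex. In Section 3 we study its fundamental group, and we attach to each perspectivity between two pencils a surjection onto the group of a configuration space. Section 4 contains reminders on Malcev Lie algebras. In Section 5 we show that derivations descend along these surjections. In Section 6 we associate with a derivation a function of four concurrent pseudolines. It is invariant under perspectivities and satisfies the functional equations of the Rogers dilogarithm. In the last section we construct arrangements on which no such function exists. In the smaller example, the same number would have to equal $2/5$, its value for a regular pentagon, and $1/2$, its value for a harmonic pencil.

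Some ingredients have precedents. Proposition \ref{deriv} is a Lie algebra form of rigidity phenomena for pure braid groups studied by Nakamura \cite{Na}, and its proof is related to the treatment of special derivations in \cite{AKKN}. Lemma \ref{three} is the infinitesimal form of the computation of the coefficient $1/24$ of an associator \cite{Dr}. The Rogers dilogarithm also appears in the study of real configurations by Gelfand and MacPherson \cite{GM}.

\section{Connection on the configuration space $\Cf_2(\Sigma)$ and its Lie algebra}

In this section we define a Lie algebra $\fp$ (\S1.1) and a flat connection with values in it (\S1.2). We then study centralizers (\S1.3) and derivations (\S1.4) of $\fp$. We fix $m\geq 3$ and real numbers $a_1<\dots<a_m$, and put
\[
a_0=\infty,\qquad \Sigma=\PP^1(\C)\setminus\{a_0,\dots,a_m\},\qquad \Cf_2(\Sigma)=\{(x,y)\in\Sigma^2\mid x\neq y\}.
\]

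\subsection{The Lie algebra $\fp$}
Let $\ff$ be the complex Lie algebra generated by $t_0,\dots,t_m$ with the relation $\sum t_i=0$. It is free on $t_1,\dots,t_m$, and its enveloping algebra is $A=\C\langle t_1,\dots,t_m\rangle$.

\begin{definition}
The Lie algebra $\fp$ is generated by $u_i,v_i$ $(1\leq i\leq m)$ and $w$, all of degree one, with the relations
\begin{equation}\label{rel}
[u_i,v_j]=0\quad (i\neq j),\qquad [u_i+w,v_i]=[v_i+w,u_i]=[u_i+v_i,w]=0.
\end{equation}
\end{definition}

Put $u_0=-w-\sum_{i\geq1}u_i$ and $v_0=-w-\sum_{i\geq1}v_i$. The relations \eqref{rel} then hold for all indices in $\{0,\dots,m\}$, so the permutations of this set act on $\fp$. We have two projections $\pr_1,\pr_2:\fp\to\ff$. The first sends $u_i$ to $t_i$ and kills $w$ and the $v_i$. The second sends $v_i$ to $t_i$ and kills $w$ and the $u_i$. Put $\fk=\ker\pr_1\cap\ker\pr_2$.

\begin{lemma}\label{structure}
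\begin{enumerate}
\item The Lie algebra $\ker\pr_1$ is free on $v_1,\dots,v_m,w$, and $\ker\pr_2$ is free on $u_1,\dots,u_m,w$.
\item The Lie algebra $\fk$ is free. There is an isomorphism $\fk/[\fk,\fk]\simeq A$ sending $w$ to $1$, under which, for $i,j\geq1$ and $a\in A$,
\[
[u_i,a]=t_ia,\qquad [v_i,a]=-at_i,\qquad [u_i,v_j]=-\delta_{ij}t_i.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The relations are equivalent to $[u_i,v_j]=\delta_{ij}[v_i,w]$ and $[u_i,w]=[w,v_i]$. So $\fp$ is the semidirect product of the free Lie algebra on $v_1,\dots,v_m,w$ by the free Lie algebra on $u_1,\dots,u_m$. Together with the symmetry exchanging $u$ and $v$, this gives (1).

The ideal $\fk$ is generated by $w$ in $\ker\pr_1$. By Lazard elimination, it is free on the elements $\ad v_{i_1}\cdots\ad v_{i_r}(w)$. Its abelianization is a module over $\fp/\fk=\ff\times\ff$, that is, an $A$-bimodule. It is free on $w$ as a right module, and $[u_i+v_i,w]=0$ says that $t_iw=wt_i$. This gives (2).
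\end{proof}

\subsection{The connection and its monodromy}\label{connection}
Consider the $1$-forms
\[
\omega=\frac1{2\pi\mathrm i}\Big(\sum_{i=1}^m u_i\frac{dx}{x-a_i}+\sum_{i=1}^m v_i\frac{dy}{y-a_i}+w\frac{dx-dy}{x-y}\Big),\qquad
\omega_\Sigma=\frac1{2\pi\mathrm i}\sum_{i=1}^m t_i\frac{dx}{x-a_i}
\]
on $\Cf_2(\Sigma)$ and $\Sigma$. They are closed, and \eqref{rel} gives $\omega\wedge\omega=0$. We compose paths from left to right. The equations $dF=F\omega$ and $dF=F\omega_\Sigma$ then define monodromy representations
\[
\rho:\pi_1(\Cf_2(\Sigma))\to\exp\widehat\fp,\qquad \rho_\Sigma:\pi_1(\Sigma)\to\exp\widehat\ff,
\]
where the hat denotes completion for the degree. They have three standard properties.
\begin{enumerate}
\item A meridian of $a_i$ is sent by $\rho_\Sigma$ to a conjugate of $e^{t_i}$, for $0\leq i\leq m$. Meridians of $x=a_i$, $y=a_i$ and $x=y$ are sent by $\rho$ to conjugates of $e^{u_i}$, $e^{v_i}$ and $e^w$.
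\item Moving the base point along a path changes $\rho_\Sigma$ by an inner automorphism of $\exp\widehat\ff$.
\item The representations $\pr_1\circ\rho$ and $\pr_2\circ\rho$ are the pullbacks of $\rho_\Sigma$ by the two projections $\Cf_2(\Sigma)\to\Sigma$.
\end{enumerate}

\subsection{Centralizers}
In a free Lie algebra, the centralizer of a free generator is the line that it spans. We use this fact repeatedly.

\begin{lemma}\label{central}
A homogeneous element $\zeta\in\fp$ vanishes in each of the following cases:
\begin{enumerate}
\item $\zeta$ commutes with $w,v_1,\dots,v_m$, or with $w,u_1,\dots,u_m$;
\item $\zeta\in\fk$, and $\zeta$ commutes with $u_i$ or with $u_i+v_j$, for some distinct $i,j\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take the first alternative. Since $\pr_2(\zeta)$ commutes with $t_1$ and $t_2$, it is zero. So $\zeta$ lies in the free Lie algebra $\ker\pr_2$ and commutes with its generator $w$. Hence $\zeta\in\C w$, and $\zeta=0$ because $[w,v_1]\neq0$.

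(2) The given element acts on $\fk/[\fk,\fk]=A$ by $a\mapsto t_ia$ or by $a\mapsto t_ia-at_j$. Grade $A^{\otimes r}$ by the number of letters $t_i$. The highest part of the induced action on $A^{\otimes r}$ is the sum of the left multiplications by $t_i$ on the $r$ factors. It is injective, because $A^{\otimes r}$ is a free module over the polynomial ring in these $r$ operators. Since $\fk$ is free, the quotients of its lower central series embed in the $A^{\otimes r}$. So the action on $\fk$ is injective.
\end{proof}

\subsection{Derivations}

\begin{proposition}\label{deriv}
Let $\theta$ be a homogeneous derivation of $\fp$ of degree $d\in\{0,1,2\}$.
\begin{enumerate}
\item It preserves $\ker\pr_1$ and $\ker\pr_2$, and so induces derivations $\theta_1$ and $\theta_2$ of $\ff$.
\item The derivation $\theta_1-\theta_2$ is inner.
\item If $d=0$, there is a scalar $\eps$ with $\theta_1(t_i)=\eps t_i$ for $0\leq i\leq m$. If $d>0$, then $\theta_1(t_i)\in[\ff,t_i]$ for $0\leq i\leq m$.
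\end{enumerate}
\end{proposition}

\begin{proof}
Apply $\pr_1\circ\theta$ to \eqref{rel}. We find that $\pr_1\theta(v_j)$ commutes with $t_i$ for $i\neq j$, and that $\pr_1\theta(w)$ commutes with every $t_i$. As $m\geq3$, these elements vanish. This and the symmetric argument prove (1).

Hence $\theta$ preserves $\fk$. We now compute modulo $[\fk,\fk]$, using Lemma \ref{structure}. Let $a\in A$ be the class of $\theta(w)$, which has degree $d$. Applying $\theta$ to $[u_i+v_i,w]=0$ gives
\[
\theta_1(t_i)-\theta_2(t_i)=at_i-t_ia\qquad(1\leq i\leq m).
\]
For $d=0$ the right-hand side vanishes. For $d>0$, decompose $a$ according to $A\simeq\bigoplus_r S^r(\ff)$, an isomorphism of $\ff$-modules. The components with $r\neq1$ commute with all $t_i$, so they vanish. Thus $a\in\ff$, which proves (2).

Fix $i\geq1$. Write $\theta(u_i)=f(u)+\alpha$ and $\theta(v_i)=g(v)+\beta$, with $f=\theta_1(t_i)$, $g=\theta_2(t_i)$ and $\alpha,\beta\in\fk$. Applying $\theta$ to $[u_i,v_i+w]=0$ gives
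\[
[f(u),v_i]+\alpha t_i+[u_i,g(v)]+t_i\beta+f+t_ia=0\quad\text{in }A.
\]
By Lemma \ref{structure}, $[f(u),v_i]\in At_i$ and $[u_i,g(v)]\in t_iA$. So every monomial of $f$ begins or ends with $t_i$.

For $d=0$ this gives $f\in\C t_i$, and for $d=1$ it gives $f\in[\ff,t_i]$. Let $d=2$. The part of $f$ which does not involve $t_i$ vanishes, and the part quadratic in $t_i$ lies in $[\ff,t_i]$. The part linear in $t_i$ can be written $\sum_{j,l\neq i}c_{jl}[t_j,[t_l,t_i]]$. In it, the coefficient of $t_jt_it_l$ is $-c_{jl}-c_{lj}$, which must vanish. So this part equals $\frac12\sum c_{jl}[[t_j,t_l],t_i]$, and $f\in[\ff,t_i]$.

The case $i=0$ follows by permuting the indices. For $d=0$, the relation $\sum t_i=0$ shows that the $m+1$ scalars obtained are equal.
\end{proof}

\section{Reminders on Salvetti complexes}

The material of this section comes from \cite{BLSWZ}, \cite{BZ} and \cite{Sa}.

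A \emph{pseudoline arrangement} $\cA$ is a finite family of non-separating simple closed curves in $\PP^2(\R)$, not all concurrent, any two of which meet in exactly one point, where they cross. We call these curves the lines of $\cA$. By the Folkman--Lawrence theorem, pseudoline arrangements represent the simple oriented matroids of rank three, up to reorientation. The underlying matroid records which lines are concurrent.

The lift of $\cA$ to $S^2$ divides the sphere into vertices, edges and chambers. The Salvetti complex $\Sal(\cA)$ has one $0$-cell for each chamber. Its fundamental groupoid $\cG(\cA)$ on these points has the following presentation. There is a generator $h(T,T')$ for each ordered pair of adjacent chambers. There is a relation for each vertex $p$ and each chamber $T$ at $p$: the two minimal galleries going round $p$ from $T$ to the opposite chamber $T^p$ are equal. We write $G(\cA)$ for the group of $\cG(\cA)$ at a chamber.

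A \emph{meridian} of a line $L$ is a conjugate of a loop $h(T,T')h(T',T)$, where $T$ and $T'$ are adjacent across $L$. We use three known facts.
\begin{enumerate}
\item[(S1)] All minimal galleries between two chambers $T$ and $T'$ define the same morphism, again denoted $h(T,T')$ (\cite[\S4.4]{BLSWZ}).
\item[(S2)] The cohomology ring of $\Sal(\cA)$ is the Orlik--Solomon algebra of the matroid (\cite{GR}, \cite{BZ}). In particular it is generated in degree one, and $H_1$ is free on the classes $[L]$ of the meridians, $L\in\cA$.
\item[(S3)] If the lines are straight, $\Sal(\cA)$ is homotopy equivalent to the complement in $\C^3$ of the corresponding complex planes. The $0$-cells correspond to real points in the chambers, and the generators $h(T,T')$ to positive half-turns round the planes (\cite{Sa}).
\end{enumerate}

\section{Study of the fundamental groups}

We first establish relations between meridians (\S3.1). We then define the quotients of $G(\cA)$ attached to pencils (\S3.2) and to perspectivities (\S3.3).

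\subsection{Relations in $G(\cA)$}
Put $\Delta=h(T,-T)h(-T,T)$, where $T$ is the base chamber and $-T$ is its antipode. For a subarrangement $\cB\subset\cA$, there is a functor $\cG(\cA)\to\cG(\cB)$. It sends each chamber to the chamber of $\cB$ containing it, and sends the generators crossing a line outside $\cB$ to identities.

\begin{lemma}\label{meridians}
\begin{enumerate}
\item The element $\Delta$ is central in $G(\cA)$, and its class is $\sum_{L\in\cA}[L]$.
\item All meridians of a line $L$ are conjugate. For each vertex $p$ on $L$, one of them commutes with an element $\Delta_p$ of class $\sum_{L'\ni p}[L']$.
\item The morphism $G(\cA)\to G(\cB)$ is surjective and sends $\Delta$ to $\Delta$. Its kernel is normally generated by the meridians of the lines outside $\cB$.
\end{enumerate}
\end{lemma}

\begin{proof}
For adjacent chambers $T$ and $T'$, (S1) gives
\[
h(T,T')h(T',-T')=h(T,-T)h(-T,-T'),
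\]
since both sides equal $h(T,T')h(T',-T)h(-T,-T')$. Applying this twice proves (1). The same identity holds for chambers at a vertex $p$, with $T^p$ in place of $-T$. It shows that the meridians on two consecutive edges of $L$ are conjugate. It also shows that $\Delta_p=h(T,T^p)h(T^p,T)$ commutes with $h(T,T')h(T',T)$. This proves (2).

For (3) it is enough to delete one line $L$. Once its meridians are killed, the two generators crossing an edge of $L$ are mutually inverse. They identify the two halves of a chamber of $\cB$. At a vertex where $L$ meets only one other line, the relations identify the generators crossing the two halves of an edge of $\cB$. At the other vertices they become the relations of $\cB$. We thus obtain the presentation of $\cG(\cB)$. Minimal galleries are sent to minimal galleries, so $\Delta$ is sent to $\Delta$.
\end{proof}

\subsection{Pencils}\label{pencils}
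Let $Q\subset\PP^1(\R)$ be a finite set with at least three points, and put $\Sigma_Q=\PP^1(\C)\setminus Q$. Let $\Pi_Q$ be the fundamental groupoid of $\Sigma_Q$, with one base point in each interval of $\PP^1(\R)\setminus Q$. It is generated by the positive half-turns $h(I,I')$ between adjacent intervals. Its two relations say that the product of the half-turns round the circle, in either direction, is trivial. Complex conjugation acts by $h(I,I')\mapsto h(I',I)^{-1}$. So $\Pi_Q$, with its meridians and its conjugation, depends only on the \emph{circular order} of $Q$, by which we mean its cyclic order up to reversal.

A \emph{pencil} of $\cA$ is a set $Q$ of at least three concurrent lines. It has a circular order, and its lines divide $\PP^2(\R)$ into sectors, which correspond to the intervals. Send each chamber to the sector containing it, each generator crossing a line of $Q$ to the corresponding half-turn, and the other generators to identities. This respects the relations, and defines a functor
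\[
\psi_Q:\cG(\cA)\longrightarrow\Pi_Q.
\]
These functors are compatible with the inclusions of pencils.

\subsection{Perspectivities}

\begin{definition}
A \emph{perspectivity} of $\cA$ consists of two pencils
\[
Q=\{L_0,U_1,\dots,U_m\},\qquad Q'=\{L_0,V_1,\dots,V_m\}\qquad(m\geq3)
\]
with distinct centres $o$ and $o'$, together with a line $W\in\cA$, the \emph{axis}, which avoids $o$ and $o'$ and contains each point $U_i\cap V_i$. We also give this name to the bijection $Q\to Q'$ which fixes $L_0$ and sends $U_i$ to $V_i$.
\end{definition}

The pencils need not contain all the lines through $o$ or $o'$.

\begin{proposition}\label{persp}
A perspectivity preserves the circular order. Put $\cB=Q\cup Q'\cup\{W\}$. After renumbering, there is a surjection $\psi:G(\cA)\to\pi_1(\Cf_2(\Sigma))$ with the following properties.
\begin{enumerate}
\item Its kernel is normally generated by $\Delta$ and the meridians of the lines outside $\cB$.
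\item It sends the meridians of $U_i$, $V_i$ and $W$ to meridians of $x=a_i$, $y=a_i$ and $x=y$.
\item Its composites with the two projections to $\Sigma$ are $\psi_Q$ and $\psi_{Q'}$, where $U_i$ and $V_i$ are identified with $a_i$, and $L_0$ with $a_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
In the plane $\PP^2(\R)\setminus L_0$ the $U_i$ are pairwise disjoint, and so are the $V_i$. They form a grid. The axis crosses each family consecutively, and it crosses $U_i$ and $V_i$ at the same time. So if the $U_i$ are numbered consecutively, the same is true of the $V_i$. It follows that $\cB$ defines the same cell complex as the straight arrangement formed by $x=a_i$, $y=a_i$, $x=y$ and the line at infinity.

The complement of this straight arrangement in $\PP^2(\C)$ is $\Cf_2(\Sigma)$. By (S3), $G(\cB)$ is the fundamental group of a $\C^\times$-bundle over it, and $\Delta$ is the class of the fibre. We define $\psi$ as the composite $G(\cA)\to G(\cB)\to\pi_1(\Cf_2(\Sigma))$. Then (1) follows from Lemma \ref{meridians}, and (2) and (3) hold on half-turns.
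\end{proof}

\section{Reminders on the Malcev Lie algebra of a group}

We refer to \cite{Qu} and \cite{SW} for this section. For a finitely generated group $G$, let $\fm(G)$ be its complex Malcev Lie algebra. We denote lower central series by $\Gamma_r$, and put
\[
\fm_r(G)=\fm(G)/\Gamma_{r+1}.
\]
This nilpotent Lie algebra depends only on $G/\Gamma_{r+1}G$, and its abelianization is $H_1(G,\C)$. If $G\to G'$ is surjective and its kernel is normally generated by elements $g_i$, then $\fm_r(G)\to\fm_r(G')$ is surjective and its kernel is the ideal generated by the $\log g_i$.

Conjugating a derivation by an inner automorphism changes it by an inner derivation. So the \emph{outer class} of a derivation, that is, its class modulo inner derivations, does not depend on the choice of a base point.

\begin{theorem}[\cite{Ko}]\label{kohno}
The representations $\rho$ and $\rho_\Sigma$ induce isomorphisms $\fm(\pi_1(\Cf_2(\Sigma)))\simeq\widehat\fp$ and $\fm(\pi_1(\Sigma))\simeq\widehat\ff$.
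\end{theorem}

This can be seen by the argument of \cite[\S5]{Ma}. The relations between meridians give a surjection from $\fp$ onto the associated graded of the Malcev Lie algebra. The monodromy gives a map in the other direction, and the composite is the identity on generators.

We also use the following facts.
\begin{enumerate}
\item[(M1)] A group is $1$-formal if its Malcev Lie algebra is the completion of a quadratic Lie algebra. The fundamental group of a formal space is $1$-formal \cite{Sul}.
\item[(M2)] If $G$ is the fundamental group of a smooth connected complex algebraic variety, then $\fm(G)$ is the completion of a graded Lie algebra with generators of degrees $1$ and $2$ \cite{Mo}.
\item[(M3)] Let $X$ be a finite connected complex with fundamental group $G$, and let $\widehat{\mathbb L}$ be the completed free Lie algebra on $H_1(X,\C)$. Take a surjection $\widehat{\mathbb L}\to\fm(G)$ inducing the identity on $H_1$. Its kernel is the closed ideal generated by the image of a linear map $H_2(X,\C)\to\Gamma_2\widehat{\mathbb L}$, whose quadratic part is dual to the cup product.
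\end{enumerate}
In the situations of (M1) and (M2), the grading defines a derivation of $\fm_4(G)$ which is invertible on $H_1(G,\C)$.

\section{Descent of derivations along a perspectivity}

In this section we combine the relations of Section 3 with the monodromy of Section 1. We show that a derivation of $\fm_4(G(\cA))$ induces the same outer derivation on two pencils in perspective.

\subsection{Peripheral derivations}

\begin{definition}
A derivation $D$ of $\fm_3(\pi_1(\Sigma_Q))$ is \emph{peripheral of weight} $\eps\in\C$ if, for the logarithm $X$ of every meridian, there is an element $Y$ such that
\[
DX=\eps X+[Y,X].
\]
\end{definition}

It suffices to check this for one meridian of each point of $Q$, and the property depends only on the outer class of $D$. Such a derivation acts on $H_1$ by the scalar $\eps$. It preserves the ideal generated by each meridian. So it induces a peripheral derivation of weight $\eps$ for every subset of $Q$ with at least three points.

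\subsection{The descent}

\begin{proposition}\label{descent}
Let $D$ be a derivation of $\fm_4(G(\cA))$, and let $Q\to Q'$ be a perspectivity. There are unique derivations $D_Q$ of $\fm_3(\pi_1(\Sigma_Q))$ and $D_{Q'}$ of $\fm_3(\pi_1(\Sigma_{Q'}))$ such that
\[
D_Q\circ\psi_Q=\psi_Q\circ D,\qquad D_{Q'}\circ\psi_{Q'}=\psi_{Q'}\circ D.
\]
They are peripheral, and their outer classes correspond under the perspectivity.
\end{proposition}

\begin{proof}
Uniqueness holds because $\psi_Q$ and $\psi_{Q'}$ are surjective. By Proposition \ref{persp} and Theorem \ref{kohno}, $\psi$ induces a surjection from $\fm_4(G(\cA))$ onto $\fq=\fp/\Gamma_5\fp$. Put $\delta=\psi\circ D$. It satisfies
\[
\delta[X,X']=[\delta X,\psi X']+[\psi X,\delta X'].
\]

\emph{Step 1. If $X$ is the logarithm of $\Delta$, or of a meridian of a line $L\notin\cB$, then $\delta X\in\Gamma_4\fq$.}

Suppose not, and let $\zeta\in\fp$ be the lowest term of $\delta X$. It has degree at most three, so its brackets with elements of degree one can be read in $\fq$. If $X=\log\Delta$, then $DX$ is central. Hence $\zeta$ is central in $\fp$, which contradicts Lemma \ref{central}(1).

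Let $X$ be the logarithm of a meridian of $L$. Since $\psi X=0$, replacing $X$ by a conjugate replaces $\delta X$ by a conjugate, and does not change $\zeta$. For a vertex $p$ on $L$, Lemma \ref{meridians}(2) allows us to assume $[X,\log\Delta_p]=0$. Applying $\delta$ gives $[\delta X,\psi\log\Delta_p]=0$. Therefore
\[
[\zeta,\sigma_p]=0\quad\text{for every vertex $p$ on $L$},
\]
where $\sigma_p\in\fp$ is the sum of the classes of the lines of $\cB$ through $p$.

Suppose that $L$ passes through $o$. It then meets each of $W,V_1,\dots,V_m$ at a point lying on no other line of $\cB$. So $\zeta$ commutes with $w,v_1,\dots,v_m$, and $\zeta=0$ by Lemma \ref{central}(1). The case of $o'$ is symmetric.

Suppose that $L$ avoids $o$ and $o'$. For $p=L\cap U_i$, the element $\sigma_p$ is $u_i$, or $u_i+v_j$ with $j\neq i$, or $u_i+v_i+w$. In each case $\pr_1(\sigma_p)=t_i$. So $\pr_1(\zeta)$ commutes with all $t_i$ and vanishes. Likewise $\pr_2(\zeta)=0$, and $\zeta\in\fk$. The third case occurs for at most one $i$, because $L$ meets $W$ only once. Lemma \ref{central}(2) now gives $\zeta=0$. This contradiction completes Step 1.

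\emph{Step 2. There is a derivation $D'$ of $\fq$ with $D'\psi\equiv\psi D$ modulo $\Gamma_4\fq$.}

Choose one meridian for each line outside $\cB$. By (S2), the classes of these meridians and of $\Delta$ are linearly independent in $H_1$. So there is a linear map $\eta:H_1(G(\cA),\C)\to\Gamma_4\fq$ which agrees with $\delta$ on their logarithms. Since $\Gamma_4\fq$ is central, $\delta-\eta$ satisfies the same Leibniz rule as $\delta$. It vanishes on generators of the ideal $\ker\psi$, hence on $\ker\psi$, and so defines $D'$.

\emph{Step 3. Conclusion.}

The homogeneous components of $D'$ of degrees $0$, $1$ and $2$ preserve the relations \eqref{rel}, since the conditions to be checked have degree at most four. So they are derivations of $\fp$, and Proposition \ref{deriv} applies to them. It follows that $D'$ induces two derivations of $\ff/\Gamma_4\ff$, through $\pr_1$ and $\pr_2$. They differ by an inner derivation, and they send each $t_i$ into $\eps t_i+[\ff,t_i]$, for one scalar $\eps$.

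Carry them to $\fm_3(\pi_1(\Sigma))$ by $\rho_\Sigma$. By property (3) of \S\ref{connection} and Proposition \ref{persp}(3), we obtain $D_Q$ and $D_{Q'}$. By property (1) they are peripheral. By property (2) they have the same outer class.
\end{proof}

\section{The relations of the Rogers dilogarithm}

We attach to a peripheral derivation an element of degree two for each real interval (\S6.1), and compute it for three points (\S6.2). From this we deduce the functional equations (\S6.3) and the obstruction (\S6.4).

Throughout, $Q\subset\PP^1(\R)$ is finite, and $D$ is a peripheral derivation of $\fm_3(\pi_1(\Sigma_Q))$ of weight $\eps$. We write $t_a\in H_1(\Sigma_Q,\C)$ for the class of a meridian of $a\in Q$. We identify $\Gamma_2/\Gamma_3$ with $\Lambda^2H_1(\Sigma_Q,\C)$.

\subsection{The element attached to an interval}
Let $I$ be an interval of $\PP^1(\R)\setminus Q$, oriented from its end $a$ to its end $b$. Take the base point in $I$. Complex conjugation then induces an involution $c_I$ of $\fm_3(\pi_1(\Sigma_Q))$, which is $-1$ on $H_1$. We call its eigenvectors even or odd. Even elements lie in $\Gamma_2$.

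Let $X_a$ and $X_b$ be the logarithms of the meridians $h(I,I')h(I',I)$, where $I'$ is the interval beyond $a$, respectively beyond $b$. They are odd. Write
\[
DX_a=\eps X_a+[Y_a,X_a],\qquad DX_b=\eps X_b+[Y_b,X_b].
\]
Here $Y_a$ is determined modulo $\C X_a+\Gamma_3$, and similarly for $Y_b$. Adding an inner derivation to $D$ adds the same element to $Y_a$ and $Y_b$. Hence
\[
\Phi_I=(\text{even part of }Y_b-Y_a)\bmod\Gamma_3\ \in\ \Lambda^2H_1(\Sigma_Q,\C)
\]
depends only on the outer class of $D$. It changes sign with the orientation of $I$.

Fix an orientation of $\PP^1(\R)$. For distinct $a,b\in Q$, let $\Phi_{ab}$ be the sum of the $\Phi_I$ over the intervals of the positive arc from $a$ to $b$.

\begin{lemma}\label{forget}
Let $Q'\subset Q$ contain $a$, $b$ and at least one other point. The image of $\Phi_{ab}$ in $\Lambda^2H_1(\Sigma_{Q'},\C)$ is the element $\Phi_{ab}$ attached to the derivation induced by $D$.
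\end{lemma}

\begin{proof}
It is enough to remove one point $j$. The elements $\Phi_I$ for intervals not ending at $j$ are clearly preserved. Let $I$ go from $i$ to $j$, and let $I'$ go from $j$ to $k$. Transport along $h(I,I')$ carries the meridian of $j$ based on $I$ to the one based on $I'$. So the same element $Y_j$ can be used for both intervals. Once $j$ is removed, this half-turn is homotopic to a real segment, and it identifies $c_I$ with $c_{I'}$. The image of $\Phi_I+\Phi_{I'}$ is therefore the even part of $Y_k-Y_i$, as required.
\end{proof}

\subsection{The case of three points}

\begin{lemma}\label{three}
If $Q$ has three points and $I$ goes from $a$ to $b$, then $\Phi_I=-\frac{\eps}{12}[t_a,t_b]$.
\end{lemma}

\begin{proof}
The Lie algebra is free nilpotent of class three on $X=X_a$ and $X'=X_b$. Put $C=[X,X']$. The logarithm of a meridian of the third point is conjugate to $-Z$, where
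\[
Z=\log\big(e^{X/2}e^{X'}e^{X/2}\big)=X+X'+\tfrac1{24}[C,X]+\tfrac1{12}[C,X'].
\]
The elements $X$, $X'$ and $Z$ are odd. So we may replace $D$ by $\frac12(D+c_IDc_I)$, which replaces the elements $Y$ by their even parts. After subtracting an inner derivation, we have
\[
DX=\eps X,\qquad DX'=\eps X'+\alpha[C,X'],\qquad DZ=\eps Z+\beta[C,Z]
\]
for some scalars $\alpha,\beta$, and $\Phi_I=\alpha C$. Computing $DZ-\eps Z$ from the first two formulas gives
\[
\tfrac\eps{12}[C,X]+\big(\alpha+\tfrac\eps6\big)[C,X']=\beta[C,X]+\beta[C,X'].
\]
Hence $\beta=\eps/12$ and $\alpha=-\eps/12$.
\end{proof}

\subsection{Rogers functions}

\begin{definition}
Suppose $|Q|\geq4$. A \emph{Rogers function of weight $\eps$} on $Q$ is a function $\lambda$, defined on the quadruples of distinct points of $Q$ listed in circular order (in either direction), such that
\begin{gather}
\lambda(a,b,c,d)=\lambda(b,a,d,c),\qquad \lambda(a,b,c,d)+\lambda(b,c,d,a)=\eps,\label{R1}\\
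\sum_{i\in\Z/5}\lambda(b_i,b_{i+1},b_{i+2},b_{i+3})=2\eps,\label{R2}
\end{gather}
the last equation holding for any five points $b_i$ in circular order.
\end{definition}

\begin{remark}\label{rogers}
The normalized Rogers dilogarithm
\[
\Rog(z)=\frac6{\pi^2}\Big(\mathrm{Li}_2(z)+\frac12\log z\,\log(1-z)\Big)
\]
increases from $0$ to $1$ on $(0,1)$. Let $\chi(a,b,c,d)=\frac{(b-a)(d-c)}{(c-a)(d-b)}$ be the cross-ratio. The reflection and five-term relations (see \cite{Za}) say that $\Rog\circ\chi$ is a Rogers function of weight one. With $\varphi=(1+\sqrt5)/2$, they give $\Rog(\varphi^{-2})=2/5$ and $\Rog(\varphi^{-1})=3/5$.
\end{remark}

\begin{proposition}\label{function}
The outer class of $D$ determines a Rogers function of weight $\eps$ on $Q$. The construction is compatible with passing to subsets, and with bijections preserving the circular order.
\end{proposition}

\begin{proof}
Fix an orientation of the circle. For three distinct points $i,j,k\in Q$, the space $\Lambda^2H_1(\Sigma_{\{i,j,k\}},\C)$ is spanned by $[t_i,t_j]=[t_j,t_k]=[t_k,t_i]$. Write the image of $\Phi_{ab}$ in it as
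\[
-\tfrac1{12}\,\ell_{ab}(i,j,k)\,[t_i,t_j].
\]
If $\Phi_{ab}=-\frac1{24}\sum\phi_{rs}[t_r,t_s]$ with $\phi$ antisymmetric, then $\ell_{ab}(i,j,k)=\phi_{ij}+\phi_{jk}+\phi_{ki}$. So $\ell_{ab}$ is alternating, and
\begin{equation}\label{cocycle}
\ell_{ab}(j,k,l)-\ell_{ab}(i,k,l)+\ell_{ab}(i,j,l)-\ell_{ab}(i,j,k)=0.
\end{equation}
It is additive with respect to the arc. By Lemmas \ref{forget} and \ref{three}, $\ell_{ab}(a,b,c)=\eps$ when $(a,b,c)$ is positively ordered.

For a quadruple $(a,b,c,d)$ in circular order, take the orientation which makes it positive, and put
\[
\lambda(a,b,c,d)=\ell_{ab}(a,c,d).
\]
This definition involves only the circular order. By Lemma \ref{forget}, it is compatible with passing to subsets. Equation \eqref{cocycle} for the points $a,b,c,d$ gives a second expression,
\[
\lambda(a,b,c,d)=\ell_{ab}(b,c,d).
\]
Reversing the orientation changes the sign of the element attached to the arc. So $\lambda(b,a,d,c)=-\ell_{ab}(b,d,c)=\lambda(a,b,c,d)$. Moreover
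\[
\eps=\ell_{ac}(a,c,d)=\ell_{ab}(a,c,d)+\ell_{bc}(c,d,a)=\lambda(a,b,c,d)+\lambda(b,c,d,a).
\]
This proves \eqref{R1}.

Let $(a,b,c,d,e)$ be positively ordered. By additivity,
\[
\ell_{ab}(c,d,e)=\ell_{eb}(e,c,d)-\ell_{ea}(e,c,d)=\lambda(e,b,c,d)-\lambda(e,a,c,d).
\]
Equation \eqref{cocycle} for the points $a,c,d,e$ therefore reads
\[
\lambda(e,b,c,d)-\lambda(e,a,c,d)-\lambda(a,b,d,e)+\lambda(a,b,c,e)-\lambda(a,b,c,d)=0.
\]
By \eqref{R1}, the first four values are respectively $\eps-\lambda(b,c,d,e)$, $\lambda(c,d,e,a)$, $\lambda(d,e,a,b)$ and $\eps-\lambda(e,a,b,c)$. This proves \eqref{R2}.
\end{proof}

\subsection{The obstruction}
Call a pencil of at least four lines \emph{tied} if it is contained in one of the two pencils of some perspectivity.

\begin{corollary}\label{obstruction}
Let $D$ be a derivation of $\fm_4(G(\cA))$. Every tied pencil $Q$ carries a Rogers function $\lambda_Q$, whose weight is an eigenvalue of $D$ on $H_1(G(\cA),\C)$. These functions and their weights are compatible with inclusions of pencils and with perspectivities.
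\end{corollary}

\begin{proof}
By Proposition \ref{descent}, $D$ induces a peripheral derivation $D_Q$ for each tied pencil $Q$. It is characterized by $D_Q\psi_Q=\psi_QD$, so it does not depend on the perspectivity used to construct it. Its weight is the scalar by which $D$ acts on the nonzero quotient $H_1(\Sigma_Q,\C)$ of $H_1(G(\cA),\C)$. Now apply Propositions \ref{descent} and \ref{function}.
\end{proof}

\section{Non-formal Salvetti complexes}

In this section we construct two arrangements on which the weight in Corollary \ref{obstruction} is forced to vanish (\S7.2 and \S7.3). We then treat nilpotency class three (\S7.4) and prove the main theorem (\S7.5).

\subsection{Bent lines}\label{bent}
We work in the plane with coordinates $(x,y)$, and call the line at infinity $L_0$. Let $f:\R\to\R$ be monotone and piecewise linear, equal to an affine function outside a compact set. Suppose that its slopes have absolute value in $[1/M,M]$. Its graph, completed at infinity, is a pseudoline. It crosses exactly once $L_0$, every vertical line, and every line whose slope has absolute value greater than $M$ or less than $1/M$.

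The shear $(x,y)\mapsto(x,y+\alpha x+\beta)$ preserves $L_0$ and each vertical line. For large $\alpha$, it makes the slopes of all other lines of a given arrangement greater than $M$.

\subsection{An arrangement of twenty pseudolines}
Start from the fifteen lines defined by the planes of symmetry of the regular icosahedron. The six axes through its vertices define six points, each lying on five lines. Let $o$ be one of them, and let $Q=\{L_0,U_1,\dots,U_4\}$ be its pencil, in circular order. Choose coordinates so that $L_0$ is at infinity and $U_i$ is the line $x=a_i$, with $a_1<\dots<a_4$. We add five lines:
\begin{itemize}
\item the horizontal lines $V_i:\ y=a_i$, for $i=1,2,3$;
\item the diagonal $W:\ y=x$;
\item the curve $W'$ obtained from the line $x+y=a_1+a_3$ by replacing the segment between $(a_1,a_3)$ and $(a_3,a_1)$ with two segments through $(a_2,a_2)$.
\end{itemize}
Before adding them, we apply to the icosahedral arrangement a shear with large $\alpha$. By \S\ref{bent}, the result is a pseudoline arrangement. We denote it by $\cA_{20}$.

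\begin{proposition}\label{twenty}
Let $\cA$ be a pseudoline arrangement containing $\cA_{20}$. No derivation of $\fm_4(G(\cA))$ is invertible on $H_1$.
\end{proposition}

\begin{proof}
We first find perspectivities in the icosahedral arrangement. Take the vertices of the icosahedron to be the cyclic permutations of $(0,\pm1,\pm\varphi)$. Consider the points $o=[0:1:\varphi]$ and $o'=[0:-1:\varphi]$. They lie on the mirror of the reflection $r_1$ in the first coordinate. The reflections $r_2$ and $r_3$ in the other two coordinates both exchange $o$ and $o'$, and their mirrors avoid these points.

A line and its image under a reflection meet on the mirror. So $r_2$ and $r_3$ define two perspectivities between the pencils at $o$ and at $o'$. Their composite acts on the pencil at $o$ as $r_1$, since $r_2r_3=-r_1$. By symmetry, the reflection of $Q$ in any of its five lines is a composite of two perspectivities. These reflections generate the dihedral group of order ten.

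Let $D$ be a derivation, and let $\lambda$ be the Rogers function on $Q$ given by Corollary \ref{obstruction}, of weight $\eps$. It is invariant under the dihedral group. So the five terms of \eqref{R2} are equal, and
\[
\lambda(L_0,U_1,U_2,U_3)=\tfrac25\,\eps.
\]
On the other hand, $W$ and $W'$ are the axes of two perspectivities from $\{L_0,U_1,U_2,U_3\}$ to $\{L_0,V_1,V_2,V_3\}$. They send $U_i$ to $V_i$ and to $V_{4-i}$ respectively. Hence, using \eqref{R1},
\[
\lambda(L_0,U_1,U_2,U_3)=\lambda(L_0,U_3,U_2,U_1)=\lambda(U_3,L_0,U_1,U_2)=\eps-\lambda(L_0,U_1,U_2,U_3).
\]
So the same number equals $\eps/2$. It follows that $\eps=0$, and $0$ is an eigenvalue of $D$ on $H_1$.
\end{proof}

\subsection{Two orientations of one matroid}
Let $K=\Q(\sqrt5)$. We denote its two real embeddings by the signs $\pm$, with $(\sqrt5)^+>0$. Consider the following elements of $K$:
\[
\begin{array}{c|cccc}
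i&1&2&3&4\\ \hline
z_i&\varphi^2/4&\varphi^{-2}/4&\varphi^{-1}/\sqrt5&\varphi^{-3}/(2\sqrt5)\\
1-z_i&\sqrt5\,\varphi^{-1}/4&\sqrt5\,\varphi/4&\varphi/\sqrt5&\varphi^{3}/(2\sqrt5)\\
n_i&1&-1&-8&2
\end{array}
\]
Conjugation exchanges $z_1$ and $z_2$, and sends $z_3,z_4$ to $1-z_3,1-z_4$. So all the $z_i^\pm$ lie in $(0,1)$. Put $\nu^\pm=\sum_in_i\Rog(z_i^\pm)$.

\begin{lemma}\label{bloch}
\begin{enumerate}
\item We have $\nu^+\neq\nu^-$.
\item In the $\Q$-vector space with basis $K\setminus\{0,1\}$, the element $\xi=\sum n_i[z_i]$ is a linear combination of elements
\[
\sum_{j=0}^4(-1)^j[\chi(b_0,\dots,\widehat{b_j},\dots,b_4)],
\]
where $b_0,\dots,b_4$ are distinct points of $\PP^1(K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $\Rog(1-z)=1-\Rog(z)$, we have $\nu^-=-6-\nu^+$. Moreover $z_1^+>\varphi^{-1}$ and $z_2^+,z_3^+<\varphi^{-2}$. By Remark \ref{rogers}, $\nu^+>\frac35-\frac25-\frac{16}5=-3$. So $\nu^+>\nu^-$.

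(2) The rational Bloch group of $K$ is the kernel of $[z]\mapsto z\wedge(1-z)\in\Lambda^2(K^\times\otimes\Q)$, taken modulo the elements in the statement. It is isomorphic to $K_3(K)\otimes\Q$ by Suslin \cite{Sus}, and this group vanishes for a totally real field by Borel \cite{Bo}. So it suffices to check that $\xi$ lies in the kernel. Put $\mathsf a=\varphi\wedge\sqrt5$, $\mathsf b=\varphi\wedge2$ and $\mathsf c=2\wedge\sqrt5$. The four elements $z_i\wedge(1-z_i)$ are
\[
2\mathsf a-6\mathsf b-2\mathsf c,\qquad -2\mathsf a+6\mathsf b-2\mathsf c,\qquad 2\mathsf a,\qquad 6\mathsf a+6\mathsf b.
\]
Their sum with coefficients $n_i$ is zero.
\end{proof}

Let $S_0=\{2i,\ 2i+z_i,\ 2i+1\mid 1\leq i\leq4\}$. Its twelve points are in the same order under both embeddings. The quadruple $q_i=(2i,\,2i+z_i,\,2i+1,\,\infty)$ has cross-ratio $z_i$.

\begin{lemma}\label{rigid}
There is a line arrangement $\cC$ over $K$, containing the line at infinity, whose vertical lines are exactly the lines $x=s$ for $s\in S_0$, with the following property. Suppose a pseudoline arrangement contains a projective image of the real form $\cC^\pm$, and let $D$ be a derivation as in Corollary \ref{obstruction}. Then the pencil $S_0\cup\{\infty\}$ is tied, and its Rogers function and weight satisfy
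\[
\sum_in_i\,\lambda(q_i)=\eps\,\nu^\pm.
\]
\end{lemma}

\begin{proof}
We use a classical fact. Two projectively equivalent pencils with distinct centres, in which the line joining the centres corresponds to itself, are in perspective. The axis is defined over $K$ if the pencils are.

Let $S\subset\PP^1(K)$ be a finite set containing $S_0\cup\{\infty\}$ and all the points $b_j$ used in Lemma \ref{bloch}(2). Take a pencil with centre $o$ which is projectively equivalent to $S$. Make it tied by adding a second pencil and an axis.

Next, let $(A_1,\dots,A_4)$ and $(B_1,\dots,B_4)$ be two ordered quadruples in this pencil with the same cross-ratio. Choose $j\in\{2,3\}$ with $B_j\neq A_1$, and $K$-points $o_1\in A_1$ and $o_2\in B_j$ different from $o$. Let $N$ be the line $o_1o_2$. At $o_1$, choose a quadruple with this cross-ratio whose first line is $A_1$ and whose fourth line is $N$. At $o_2$, choose one whose $j$-th line is $B_j$ and whose fourth line is $N$. Add these lines and the three axes. The two given quadruples are now joined by three perspectivities. Do this for every such pair of quadruples.

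Finally, on the line labelled $\infty$, choose a $K$-point lying on no other line. Add a copy of the pencil $S_0\cup\{\infty\}$ centred there, and the axis of its perspectivity with the original. In suitable coordinates, this copy consists of the line at infinity and the vertical lines $x=s$. This defines $\cC$.

Now fix an embedding and a derivation $D$, and put $\mu=\lambda-\eps\,\Rog\circ\chi$. On the pencil $S$ this is a Rogers function of weight zero. By \eqref{R1}, it extends uniquely to an alternating function on all ordered quadruples of distinct points. Equation \eqref{R2} then becomes
\[
\sum_{j=0}^4(-1)^j\mu(b_0,\dots,\widehat{b_j},\dots,b_4)=0,
\]
and this holds for every ordering of the five points. The perspectivities of $\cC^\pm$ are straight, so they preserve $\chi$ as well as $\lambda$ and $\eps$. Hence $\mu$ depends only on the cross-ratio of the quadruple. Lemma \ref{bloch}(2) gives $\sum n_i\mu(q_i)=0$. The last perspectivity carries this identity to the vertical pencil.
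\end{proof}

\begin{proposition}\label{two}
There are a real line arrangement $\cA^+$ and a pseudoline arrangement $\cA^-$ with isomorphic matroids, such that no derivation of $\fm_4(G(\cA^-))$ is invertible on $H_1$.
\end{proposition}

\begin{proof}
Let $f^+$ be the identity of $\R$. Let $f^-$ be the increasing piecewise linear function which sends $s^+$ to $s^-$ for $s\in S_0$, is affine between these points, and is the identity outside $[2,9]$. Define $\cA^\pm$ as the union of three parts:
\begin{itemize}
\item the image of $\cC^+$ under a shear with parameters $(\alpha,\beta)$;
\item the image of $\cC^\pm$ under a shear with parameters $(\alpha',\beta')$, followed by the exchange of $x$ and $y$;
\item the graph $W^\pm$ of $f^\pm$.
\end{itemize}
Take $\alpha$ and $\alpha'$ large. By \S\ref{bent}, $\cA^-$ is a pseudoline arrangement, and $\cA^+$ is straight. The two copies of $\cC$ share only $L_0$. The other lines of the first copy, those of the second copy, and $W^\pm$ meet $L_0$ in three disjoint sets.

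As $\beta$ varies, each finite vertex of the first copy moves vertically, and the point where a non-vertical line of that copy meets $W^\pm$ moves along $W^\pm$. The analogous statement holds for $\beta'$ and the second copy. So for generic $(\beta,\beta')$, the only points on three or more lines are those of the two copies and the twelve points $(s^+,s^\pm)$, $s\in S_0$. Each of the latter lies on exactly three lines. The arrangements $\cC^+$ and $\cC^-$ are Galois conjugate, so they have the same matroid. Hence so do $\cA^+$ and $\cA^-$.

In $\cA^-$, the line $W^-$ is the axis of a perspectivity between the pencils $S_0\cup\{\infty\}$ of the two copies. For any derivation, these two pencils therefore have the same weight $\eps$ and the same values $\lambda(q_i)$. Lemma \ref{rigid} gives $\eps\nu^+=\eps\nu^-$, and Lemma \ref{bloch}(1) gives $\eps=0$.
\end{proof}

\subsection{Nilpotency class three}
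The holonomy Lie algebra $\mathfrak h(\cA)$ is the quotient of the free Lie algebra on $H_1(\Sal(\cA),\C)$ by the image of the dual of the cup product. By (S2), it depends only on the matroid.

\begin{proposition}\label{classthree}
For every pseudoline arrangement, $\fm_3(G(\cA))\simeq\mathfrak h(\cA)/\Gamma_4$.
\end{proposition}

\begin{proof}
The assignment $h(T,T')\mapsto h(T',T)^{-1}$ respects the relations of $\cG(\cA)$. It defines an involution $c$ of $\fm(G(\cA))$ which is $-1$ on $H_1$. Lift $H_1$ to the $(-1)$-eigenspace of $c$. This gives a surjection $\widehat{\mathbb L}\to\fm(G(\cA))$, whose kernel $J$ is stable under the automorphism $(-1)^{\deg}$.

By (S2), the dual of the cup product is injective. So, by (M3), $J$ has generators $r_1,\dots,r_b$ whose quadratic parts form a basis of the relations of $\mathfrak h(\cA)$. The even parts of the $r_i$ lie in $J$ and have the same quadratic parts. They therefore span $J/[\widehat{\mathbb L},J]$, which has dimension at most $b$, and so they generate $J$. These new generators have no term of degree three.
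\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{main}
\begin{enumerate}
\item Let $\cA$ be $\cA_{20}$, or any pseudoline arrangement containing it. Then $\Sal(\cA)$ is not $1$-formal, and in particular not formal. No smooth connected complex algebraic variety has a fundamental group with the same nilpotent quotient of class four as $G(\cA)$.
\item There are a real line arrangement $\cA^+$ and a pseudoline arrangement $\cA^-$ with isomorphic matroids such that $\fm_4(G(\cA^+))\not\simeq\fm_4(G(\cA^-))$. Their Salvetti complexes have isomorphic cohomology rings and different rational homotopy types.
\item For every pseudoline arrangement $\cA$, the Lie algebra $\fm_3(G(\cA))$ depends only on the matroid.
\end{enumerate}
\end{theorem}

\begin{proof}
By (M1) and (M2), if a group $G$ is $1$-formal or is the fundamental group of a smooth variety, then $\fm_4(G)$ has a derivation which is invertible on $H_1$. So (1) follows from Proposition \ref{twenty}.

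The complex $\Sal(\cA^+)$ is formal, by (S3) and \cite{Br}. So $\fm_4(G(\cA^+))$ has such a derivation, while $\fm_4(G(\cA^-))$ has none by Proposition \ref{two}. The cohomology rings are isomorphic by (S2). This proves (2). Statement (3) is Proposition \ref{classthree}.
\end{proof}

\end{document}
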